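# Factorization of the Linearized Oseen Flow and Relaxation of Large Compressible Vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We transfer the spectral gap of the Lamb–Oseen vortex from a weighted space of vorticities to Sobolev spaces of velocities of arbitrary negative order. The proof uses the high-order factorization of semigroups of Gualdani, Mischler and Mouhot.

We then consider the barotropic compressible Navier–Stokes equations in the plane. We prove that every weak solution at finite energy distance from a vortex of circulation $\alpha$ converges in energy to the incompressible Oseen vortex. The circulation, the Mach number and the size of the perturbation are arbitrary. Vacuum is allowed and no bound on the density is assumed.

The enlarged linear theory gives the rate of convergence. For localized data and $\alpha\ne0$, the relative energy is asymptotic to an explicit constant times $\alpha^4(\log t)^2/t$, and it is carried by the sound that the vortex emits. For $\alpha=0$ we obtain the linear rate $1/t$ for large weak solutions.

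**Contents.** 1. Introduction. 2. Factorization for the linearized vortex. 3. Weak solutions and hypodissipativity. 4. The low frequencies. 5. The nonlinear relaxation.

## 1. Introduction

### 1.1. The problem at hand

We study the system
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\Delta u+\eta\nabla\operatorname{div}u \tag{1.1}
$$
in $\mathbb R^2$, with $p(\rho)=(\rho^\gamma-1)/\gamma$, $\gamma>1$ and $\eta\ge0$. Units are chosen so that the density at infinity, the speed of sound and the shear viscosity equal one. We put $\nu:=1+\eta$ and take $t=1$ as the initial time.

The Oseen vortex of circulation $\alpha\in\mathbb R$ is
$$
U(t,x):=\frac{\alpha}{2\pi}\frac{x^\perp}{|x|^2}\Big(1-e^{-|x|^2/4t}\Big).
$$
It solves the incompressible equations. For $\alpha\neq0$ it has infinite energy, and $(1,U)$ does not solve (1.1). We measure the distance to it by the relative energy
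$$
E(t):=\int_{\mathbb R^2}\Big(\frac12\rho|u-U|^2+H(\rho)\Big)dx,\qquad H(\rho):=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)}.
$$
Our question is the following:

> *Does $E(1)<\infty$ imply that $E(t)\to0$, and at what rate?*

### 1.2. Motivation

For incompressible flows with integrable vorticity, Gallay and Wayne [GW] proved that the Oseen vortex attracts all solutions, whatever the circulation. Their proof uses the maximum principle for the vorticity. In models without this principle, the results we know of require smallness. The circulation is small in exterior domains [GM1]. The perturbation is small for density-dependent incompressible fluids [R1] and around a moving disc [FH].

For compressible flows, sharp decay estimates are classical for small perturbations of a fluid at rest [MN, HZ, DX]. In the plane, Rodrigues [R2] obtained vortex-like profiles for small solutions of finite energy, hence of zero circulation. Rates for rough or large solutions in the whole space have been proved under small energy [HW] or under a priori bounds on the density [HHW]. For the large weak solutions of Lions and Feireisl [L, FNP, F], convergence to equilibrium has mostly been studied when the total mass is finite [FP, NS].

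To our knowledge, the question above was open for $\alpha\ne0$ even for small smooth data. For $\alpha=0$, we know of no rate for general weak solutions in the plane.

One obstacle is a mismatch of spaces. The spectral gap of a large vortex is known for localized vorticities. A weak solution of (1.1) has no such localization, and the energy controls its momentum flux only in $L^1+L^2$. Gualdani, Mischler and Mouhot [GMM], after [Mo], removed a similar mismatch for the Boltzmann equation. They split the generator as $\mathcal A+\mathcal B$ and iterate Duhamel's formula until the remainder falls into the small space. We use this idea to connect a convergence argument for large data with the linear theory of the vortex.

### 1.3. Main results

*Section 2* enlarges the space in which the linearized vortex is controlled (Theorem 2.1).

*Section 3* defines and constructs weak solutions. It then bounds their energy by its low-frequency part and the viscous dissipation (Proposition 3.6).

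*Section 4* estimates the low frequencies by duality and computes the sound emitted by the vortex.

*Section 5* combines these results into the theorem below. We write
$$\zeta:=\rho-1,\qquad m:=\rho u-U,$$
and $P_K$ denotes the sharp Fourier projection onto $\{|k|\le K\}$.

**Theorem 1.1.** *Let $\gamma>1$, $\eta\ge0$ and $\alpha\in\mathbb R$. Any initial datum with $E(1)<\infty$ gives rise to a global weak solution of (1.1) in the sense of Definition 3.1. Every such solution has the following properties.*

**(I)** *$E(t)\to0$ as $t\to\infty$.*

**(II)** *If, for some $\mu\in(0,1/2)$,*
$$\|P_K(\zeta,m)(1)\|_{L^2}=O(K^{2\mu})\quad\text{as }K\to0, \tag{1.2}$$
*then $E(t)=O(t^{-2\mu})$.*

**(III)** *If (1.2) holds with $\mu=1/2$, then*
$$\lim_{t\to\infty}\frac{t\,E(t)}{(\log t)^2}=c_*:=\frac{\alpha^4}{2048\,\pi^3\nu}.$$
*If moreover $\alpha=0$, then $E(t)=O(1/t)$.*

**Remarks 1.2.**

1. Condition (1.2) holds with $\mu=1/q-1/2$ when $(\zeta,m)(1)\in L^q$, $1\le q<2$. It also holds with $\mu=1/2$ when $\rho(1)\equiv1$ and $u(1)$ is the Biot–Savart field of a bounded, compactly supported vorticity of integral $\alpha$.
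2. For incompressible flows with localized vorticity, the relative energy is $O(1/t)$ [GW]. Part (III) shows that compressibility changes the rate, and that the leading term depends on the data only through $\alpha$.
3. Part (I) is proved by compactness, so the time at which the rates set in is not effective.

## 2. Factorization for the linearized vortex

### 2.1. Notation and definitions

We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb R^2)$, $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing, and $\hat f(k)=\int fe^{-ik\cdot x}dx$. The Leray projector is $\mathbb P$, and $\mathbb Q:=1-\mathbb P$. The divergence-free subspace of $H^r$ is $H^r_\sigma$, and $L^2(j)$ has norm $\|\langle\xi\rangle^j\omega\|_2$. Constants in $\lesssim$ may depend on $\gamma,\eta,\alpha$ and on the initial datum.

Let $\Pi(t,x):=-\int_{|x|}^\infty|U|^2\,dr/r$. Then
$$\partial_tU=\Delta U,\qquad U\cdot\nabla U=-\nabla\Pi,\qquad U\cdot\nabla\Pi=0.$$
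For $2<q\le\infty$ and $s\le t$, the explicit formulas give
$$
\|\partial_t^i\nabla^jU\|_q\lesssim t^{\frac1q-\frac12-i-\frac j2},\qquad
\|\partial_t^i\Pi\|_q\lesssim t^{\frac1q-1-i},\qquad
\|U(t)-U(s)\|_2^2\lesssim\log\frac ts. \tag{2.1}
$$
The value $q=2$ is allowed for $\Pi$, and for $U$ when $j\ge1$.

The incompressible equation linearized at $U$ is
$$\partial_tV=\Delta V-\mathbb P\operatorname{div}(U\otimes V+V\otimes U). \tag{2.2}$$
Let $\mathsf D_tf:=\sqrt t\,f(\sqrt t\,\cdot)$ and $U_1:=U(1,\cdot)$. In the time $\tau=\log t$, the field $\mathsf D_tV$ evolves under $\mathcal A+\mathcal B$, where
$$\mathcal AV:=-\mathbb P\operatorname{div}(U_1\otimes V+V\otimes U_1),\qquad \mathcal B:=\Delta+\tfrac12\xi\cdot\nabla+\tfrac12.$$
The semigroup of $\mathcal B$ is
$$S_{\mathcal B}(\tau)=\mathsf D_t\,e^{(t-1)\Delta}=e^{(1-1/t)\Delta}\,\mathsf D_t,\qquad t=e^\tau. \tag{2.3}$$

Set $\mathcal K(\tau):=S_{\mathcal B}(\tau)\mathcal A$. Since $\mathcal A$ maps $H^r_\sigma$ to $H^{r-1}_\sigma$, the norm of $\mathcal K(\tau)$ on $H^r_\sigma$ is $O(\tau^{-1/2})$ near $\tau=0$. The semigroup of $\mathcal A+\mathcal B$ is therefore given on every $H^r_\sigma$ by the series $S=\sum_{n\ge0}\mathcal K^{*n}*S_{\mathcal B}$, where $*$ is convolution in time.

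### 2.2. Review of the results in the small space

We use two theorems of Gallay and Wayne, both valid for every $\alpha$. Let $G:=(4\pi)^{-1}e^{-|\xi|^2/4}$.

**(GW1)** ([GW, Section 4]; see also [GM2, Section 2.1].) The linearized vorticity equation
$$\partial_\tau\omega=\Delta\omega+\tfrac12\xi\cdot\nabla\omega+\omega-U_1\cdot\nabla\omega-\alpha V\cdot\nabla G,$$
where $V$ is the Biot–Savart field of $\omega$, generates a strongly continuous semigroup on $L^2(4)$. Its norm is $O(e^{-\tau})$ on the invariant subspace $L^2_{00}(4)$ defined by $\int\omega=0$ and $\int\xi\,\omega=0$.

**(GW2)** ([GW, Proposition 1.3].) Let $\omega\in C((0,\infty);L^1\cap L^\infty)$ solve the vorticity form of the incompressible Navier–Stokes equations. If $\omega$ is bounded in $L^1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\omega=\operatorname{curl}U$.

The equation in (GW1) is the curl of $\partial_\tau V=(\mathcal A+\mathcal B)V$. If $\int\omega=0$ then $|\hat\omega(k)|\lesssim|k|\,\|\omega\|_{L^2(4)}$, so $\|V\|_2\lesssim\|\omega\|_{L^2(4)}$. Hence, for $V\in L^2_\sigma$,
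$$\|S(\tau)V\|_2\lesssim e^{-\tau}\|\operatorname{curl}V\|_{L^2(4)}\qquad\text{if }\operatorname{curl}V\in L^2_{00}(4). \tag{2.4}$$

### 2.3. Enlargement of the functional space

**Theorem 2.1.** *For all $\alpha\in\mathbb R$, $r\le0$ and $a<1$,*
$$\|S(\tau)\mathcal A\|_{H^r_\sigma\to H^r_\sigma}\le C\,\tau^{-1/2}e^{-a\tau}\qquad(\tau>0).$$

**Remarks 2.2.**

1. The semigroup $S$ has no gap on these spaces. Since $S=S_{\mathcal B}+(S\mathcal A)*S_{\mathcal B}$, the theorem says that all slow decay comes from the heat flow.
2. The abstract theorems of [GMM] do not apply as stated, because $\mathcal A$ is unbounded and $S_{\mathcal B}$ does not decay. We use their factorization formula, and their observation that a high order of iteration repairs the rate in the small space. The gain of one power of the weight in Step 2 appears in [GW, Section 2].

*Proof.* *Step 1. Decay and smoothing.* We claim that for $r\in\mathbb R$, $b<1$ and $\vartheta\in\{0,1/2\}$,
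$$\|\mathcal K(\tau)\|_{H^r_\sigma\to H^{r+\vartheta}_\sigma}\lesssim\tau^{-(1+\vartheta)/2}e^{-b\tau}. \tag{2.5}$$
For $\tau\le1$ this is heat smoothing.

For $\tau\ge1$, choose $q\in(1,2)$ with $1/q>b$. A field $V\in H^r$ is a finite sum of derivatives of $L^2$ functions. By (2.1) and Leibniz's rule, $U_1\otimes V$ is a finite sum of derivatives of $L^q$ functions. Thus, for every $j\ge0$ and $t=e^\tau$,
$$\|\mathcal K(\tau)V\|_{\dot H^j}=t^{j/2}\|e^{(t-1)\Delta}\mathcal AV\|_{\dot H^j}\lesssim t^{-1/q}\|V\|_{H^r}.$$
This proves (2.5).

*Step 2. Gain of weight.* Let $X_j\subset H^2_\sigma$ be defined by the norm $\|V\|_{H^2}+\|\langle\xi\rangle^j\operatorname{curl}V\|_{H^1}$. We have
$$\operatorname{curl}\mathcal AV=-U_1\cdot\nabla\operatorname{curl}V-\alpha V\cdot\nabla G$$
and $|U_1|\lesssim\langle\xi\rangle^{-1}$. Therefore
$$\|\operatorname{curl}\mathcal AV\|_{L^2(j+1)}\le C_j\|V\|_{X_j}. \tag{2.6}$$
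Use the second formula in (2.3). On vorticities, the dilation has norm at most $e^{\tau/2}$ in every $L^2(j)$. The heat operator gains one derivative in $L^2(j)$ at the cost $C_j(1-e^{-\tau})^{-1/2}$. With (2.5), this gives
$$\|\mathcal K(\tau)\|_{X_j\to X_{j+1}}\le C_j\,\tau^{-1/2}e^{\tau}. \tag{2.7}$$
The exponential rate here does not depend on $j$.

*Step 3. High-order iteration.* Fix $a<a'<b<1$ and $j>3$. By (2.5) and (2.7), for $n$ large in terms of $j$ and $r$,
$$\|\mathcal K^{*n}(\tau)\|_{H^r_\sigma\to X_0}\le Ce^{-b\tau},\qquad \|\mathcal K^{*n}(\tau)\|_{H^r_\sigma\to X_j}\le Ce^{2\tau}.$$
Hölder's inequality gives $\|V\|_{X_3}\le C\|V\|_{X_0}^{1-3/j}\|V\|_{X_j}^{3/j}$. Taking $j$ large and using (2.6), we find $n$ such that
$$\|\operatorname{curl}\mathcal A\mathcal K^{*n}(\tau)V\|_{L^2(4)}\le Ce^{-a'\tau}\|V\|_{H^r}. \tag{2.8}$$
This vorticity has the form $\operatorname{curl}\operatorname{div}F$ with $F\in L^{4/3}$. Test it against $\ell(\xi)\chi(\xi/R)$, with $\ell$ affine and $\chi$ a cut-off. The Hessian of this function is $O(R^{-1/2})$ in $L^4$. Letting $R\to\infty$ shows that the vorticity lies in $L^2_{00}(4)$.

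*Step 4. Factorization.* From $S\mathcal A=\sum_{l\ge1}\mathcal K^{*l}$ we get
$$S\mathcal A=\sum_{l=1}^n\mathcal K^{*l}+S*(\mathcal A\mathcal K^{*n}).$$
The sum is bounded by (2.5). The last term is $O(e^{-a'\tau})$ from $H^r_\sigma$ to $L^2_\sigma\subset H^r_\sigma$, by (2.4) and (2.8). ∎

### 2.4. The backward flow

For a vector field $\Psi$ at time $s$, define
$$g(\Psi)_i:=\sum_jU_j(\partial_j\Psi_i+\partial_i\Psi_j),\qquad [\Psi]_s:=\sum_{j=1}^3s^{\frac j2+\frac14}\|\nabla^j\Psi\|_4.$$
Sobolev's inequality gives $s\|\nabla\Psi\|_\infty+s^{3/2}\|\nabla^2\Psi\|_\infty\lesssim[\Psi]_s$.

**Corollary 2.3.** *Let $\psi_T$ be divergence-free, with $\|\psi_T\|_2\le1$ and Fourier support in $\{|k|\le\kappa/\sqrt T\}$. Let $\psi$ solve*
$$\partial_s\psi+\Delta\psi+\mathbb Pg(\psi)=0,\qquad\psi(T)=\psi_T.$$
*Then, for $1\le s\le T$ and $r\ge0$ with $r\ne4/3$,*
$$\|\psi(s)\|_{\dot H^r}\le C_{\kappa,r}\,s^{-r/2}(s/T)^{\min(r/2,\,2/3)}, \tag{2.9}$$
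$$[\psi(s)]_s+s\,[\partial_s\psi(s)]_s\le C_\kappa\,(s/T)^{2/3}. \tag{2.10}$$

*Proof.* The equation is the adjoint of (2.2). With $\tau=\log(T/t)$, this gives
$$\mathsf D_t\,\mathbb Pg(\psi(t))=t^{-1}\big(S(\tau)\mathcal A\big)^*\,\mathsf D_T\psi_T.$$
Since $\|\mathsf D_T\psi_T\|_{H^r}\le C_{\kappa,r}$, Theorem 2.1 in $H^{-r}_\sigma$ yields
$$\|\mathbb Pg(\psi(t))\|_{\dot H^r}\le C_{\kappa,r}\,t^{-1-r/2}(t/T)^{2/3}(1-t/T)^{-1/2}.$$
By Duhamel's formula for the heat equation,
$$\|\psi(s)\|_{\dot H^r}\le\|\psi_T\|_{\dot H^r}+\int_s^T\|\mathbb Pg(\psi(t))\|_{\dot H^r}\,dt,$$
and (2.9) follows.

The embedding $\dot H^{1/2}\subset L^4$ then gives $\|\nabla^j\psi\|_4\le C_{\kappa,j}s^{-j/2-1/4}(s/T)^{2/3}$ for all $j\ge1$. By Leibniz's rule and (2.1), $\|\nabla^jg(\psi)\|_2\le C_{\kappa,j}s^{-1-j/2}(s/T)^{2/3}$ for all $j\ge0$. The bound on $\partial_s\psi$ follows from the equation. ∎

## 3. Weak solutions and hypodissipativity

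### 3.1. The class of solutions

We set $v:=u-U$ and $w:=\rho v$, so that $m=w+\zeta U=v+\zeta u$. We also set $\mathcal V:=\Delta+\eta\nabla\operatorname{div}$ and
$$D:=\|\nabla v\|_2^2+\eta\|\operatorname{div}v\|_2^2,\qquad \mathcal I:=-\langle\nabla U,\nabla v\rangle-\int\rho\,(\partial_tU+u\cdot\nabla U)\cdot v\,dx.$$
Smooth solutions satisfy $E'+D=\mathcal I$.

**Definition 3.1.** A *weak solution* is a pair $(\rho,u)$ with $\rho\ge0$, $v\in L^2_{loc}([1,\infty);H^1)$ and $E$ locally bounded, such that $(\rho,\rho u)$ is weakly continuous in time in $L^1_{loc}$ and the following conditions hold.

**(S1)** The system (1.1) holds in distributions. So does
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0$$
for every $C^1$ function $b$ that is constant for large arguments.

**(S2)** There is a function $\bar E\ge E$, with $\bar E(1)=E(1)$ and $\bar E\le E+e^{-t}$ almost everywhere, such that
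$$\bar E(t)+\int_s^tD\le\bar E(s)+\int_s^t\mathcal I\qquad(1\le s\le t). \tag{3.1}$$

**Remark 3.2.** The energy is defined at every time through $|w|^2/\rho$, and it is lower semicontinuous. A solution satisfying the usual energy inequality, from $s=1$ and from almost every $s$, satisfies (S2) with $\bar E=E$ almost everywhere. The tolerance $e^{-t}$ only enlarges the class. It lets us construct solutions without proving that approximations lose no energy at infinity.

In the variables $(\zeta,m)$, the system reads
$$\partial_t\zeta+\operatorname{div}m=0,\qquad\partial_tm+\operatorname{div}\mathbb F+\nabla(p-\Pi)=\mathcal Vv, \tag{3.2}$$
where
$$\mathbb F=\rho v\otimes v+m\otimes U+U\otimes m-\zeta\,U\otimes U,\qquad p=\zeta+(\gamma-1)H(\rho).$$

**Lemma 3.3.** *Let $q_0:=2\gamma/(\gamma+1)\in(1,2)$. For $f\in\{\zeta,w,m\}$, write $f=f'+f''$ with $f'=f\mathbf 1_{\rho\le2}$. Then*
$$\|f'\|_2\lesssim E^{1/2},\qquad\|f''\|_1\lesssim E,\qquad\|f''\|_{q_0}\lesssim E^{1/q_0}, \tag{3.3}$$
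$$\|v\|_2^2\lesssim E(1+D),\qquad\|\zeta v\|_1\lesssim E(1+D^{1/2}). \tag{3.4}$$
*In particular,*
$$|\langle f,\varphi\rangle|\lesssim E^{1/2}\|\varphi\|_2+E\|\varphi\|_\infty,\qquad\|P_Kf\|_2\lesssim E^{1/2}+KE. \tag{3.5}$$

*Proof.* The function $H$ is comparable to $\zeta^2$ for $\rho\le2$ and to $\rho^\gamma$ for $\rho>2$. Hölder's inequality applied to $w=\sqrt\rho\cdot\sqrt\rho\,v$ gives (3.3). Since $|\{\rho<1/2\}|\lesssim E$,
$$\|v\|_2^2\lesssim E+E^{1/2}\|v\|_4^2\lesssim E+E^{1/2}\|v\|_2\|\nabla v\|_2,$$
which gives the first bound in (3.4). The second follows from $\|\zeta v\|_1\le\|\zeta'\|_2\|v\|_2+\|w''\|_1$. ∎

**Proposition 3.4.** *Every initial datum with $E(1)<\infty$ admits a weak solution.*

*Proof.* *Step 1. The energy inequality from the initial time.* Given a datum of finite relative energy at a time $s_0\ge1$, we construct a solution of (S1) with
$$E(t)\le E(s_0)+\int_{s_0}^t(\mathcal I-D)\qquad(t\ge s_0). \tag{3.6}$$
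We follow the method of invading domains [NS, Section 7.11]. Let $U_R:=\chi(|x|/R)U$, where the cut-off is supported in the disc $B_R$. This field is divergence-free.

For $\gamma>1$, any finite energy datum in $B_R$ has a global renormalized weak solution with no-slip condition that satisfies the energy inequality [FNP, F]. We start it from the given $\rho$ and the momentum $w+\rho U_R$. By the relative energy inequality [FJN], it satisfies (3.6) with $U_R$ in place of $U$. By (2.1) and (3.5),
$$|\mathcal I|\le\tfrac12D+C(1+E), \tag{3.7}$$
and this holds uniformly in $R$. So $E$ and $\int D$ are locally bounded, uniformly in $R$.

Under these bounds, the compactness theorem of Lions and Feireisl [F, NS] gives a subsequence whose limit satisfies (S1). Along it, $(\rho,\rho u)$ converges weakly at each time, $v$ converges weakly in $L^2_{loc}H^1$, and $\rho u\otimes u$ converges in distributions. The only global step in that theorem integrates a transport inequality against expanding cut-offs. We take them radial, so that $U$ does not contribute.

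The quantities $E$ and $\int D$ are lower semicontinuous. The term $\int\mathcal I$ converges, because its coefficients converge in $L^2\cap L^\infty$ and vanish at infinity. This gives (3.6).

*Step 2. Restarting.* We discard the energy defect whenever it becomes too large, in the spirit of [BFH]. Start with $s_0=1$ and let $\bar E$ be the right side of (3.6). The function $\bar E-E-e^{-t}$ is upper semicontinuous and negative at $s_0$. If it ever becomes nonnegative, it does so at a first time $s_1>s_0$. We restart Step 1 at $s_1$, and continue in the same way.

The concatenated solution satisfies (S1), since renormalized densities are strongly continuous in $L^1_{loc}$. It satisfies (3.1), and $\bar E$ drops by at least $e^{-s_j}$ at $s_j$. By (3.7) and Gronwall's lemma, the total drop on a bounded interval is finite. So the times $s_j$ do not accumulate. ∎

From now on we fix a weak solution.

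### 3.2. Energy estimates

The first estimate below adapts the logarithmic estimate of Gallay and Maekawa [GM1]. We put $M_T:=\bar E(T)+1/T$.

**Lemma 3.5.** *For $1\le s\le t$,*
$$\bar E(t)+\int_s^tD\lesssim\bar E(s)+1+\log(t/s), \tag{3.8}$$
$$\bar E(t)+\frac12\int_s^tD\le\bar E(s)+\int_s^t\!\!\int\rho|v|^2|\nabla U|+Cs^{-1/2}\sup_{[s,t]}\big(E^{1/2}+E\big). \tag{3.9}$$
*Moreover,*
$$\sup_{[T,2T]}\bar E+\int_T^{2T}D\lesssim M_T. \tag{3.10}$$

*Proof.* *Step 1.* Freeze $W:=U(t)$. Let $E_W$ be the energy relative to $W$, and let $\bar E_W:=E_W+\bar E-E$. Test the momentum equation with $U-W$ and the continuity equation with $\frac12(|W|^2-|U|^2)$. Both are Schwartz functions. Adding the results to (3.1) gives, in integrated form on $[s,t]$,
$$\bar E_W'+\langle\nabla u,\nabla(u-W)\rangle+\eta\|\operatorname{div}u\|_2^2\le-\int\rho\,(u\cdot\nabla W)\cdot(u-W).$$
By (2.1),
$$\|\nabla W\|_\infty+\|\nabla W\|_2^2\lesssim t^{-1},\qquad\int\rho|W\cdot\nabla W|^2\lesssim t^{-2}(1+E_W).$$
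Hence $\bar E_W'+\frac12\|\nabla u\|_2^2\le C(1+\bar E_W)/t$ on an interval of length at most $t$.

We have $\bar E_W(t)=\bar E(t)$ and $\bar E_W(s)\lesssim\bar E(s)+\log(t/s)$. Also $\int_s^t\|\nabla U\|_2^2\lesssim\log(t/s)$. Gronwall's lemma gives (3.8). In particular,
$$\bar E(t)+\int_1^tD\lesssim\log(2t). \tag{3.11}$$

*Step 2.* The identities satisfied by $U$ give
$$\mathcal I=-\int\rho\,(v\cdot\nabla U)\cdot v-\langle\zeta v,\Delta U\rangle+\langle m,\nabla\Pi\rangle.$$
By (3.4) and (3.11), the second term is at most $\frac12D+Ct^{-3/2}E$. The third equals $\frac d{dt}\langle\zeta,\Pi\rangle-\langle\zeta,\partial_t\Pi\rangle$, and by (3.5)
$$|\langle\zeta,\Pi\rangle|+t\,|\langle\zeta,\partial_t\Pi\rangle|\lesssim t^{-1/2}(E^{1/2}+E).$$
This proves (3.9).

Since $|\nabla U|\lesssim1/t$, Gronwall's lemma and Young's inequality give (3.10) for large $T$. For bounded $T$ it follows from (3.11). ∎

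### 3.3. Dissipation of the high frequencies

The next result is a compressible version of Schonbek's Fourier splitting [S, W]. The density is not dissipated directly. We control it with a pressure multiplier of the type used in [L, F], cut off at the frequency $K$.

**Proposition 3.6.** *There is $\theta>0$, and for each $\delta\in(0,1]$ a constant $C_\delta$, with the following property. Let $T\ge3$, $1/\log T\le\kappa\le\log T$ and $K=\kappa/\sqrt T$. For every interval $I\subset[T,2T]$,*
$$\frac1T\int_IE\le\frac{1+\delta}{2T}\int_I\|P_K(\zeta,m)\|_2^2+C_\delta\Big(\kappa^{-2}\int_ID+T^{-\theta}M_T+\frac1T\Big). \tag{3.12}$$

*Proof.* Constants may depend on $\delta$. Put $N^2:=E+TD$, so that $\int_IN^2\lesssim TM_T$ by (3.10). Call a term *negligible* if it is $O(T^{-\theta}N^2)$ for some $\theta=\theta(\gamma)>0$. By (3.11), factors that are positive powers of $E$, $\kappa$ or $1/\kappa$ can be absorbed by decreasing $\theta$. From (3.4) and the Gagliardo–Nirenberg inequality,
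$$\|v\|_q\lesssim T^{\frac1q-\frac12}N\qquad(2\le q<\infty). \tag{3.13}$$

*Step 1. The kinetic energy.* With $\gamma'$ the conjugate exponent of $\gamma$,
$$\int|\zeta||v|^2\lesssim E^{1/2}\|v\|_4^2+E^{1/\gamma}\|v\|_{2\gamma'}^2.$$
Since $m-v=\zeta v+\zeta U$,
$$\|P_K(m-v)\|_2\lesssim KE(1+D^{1/2})+T^{-1/2}E^{1/2}\lesssim T^{-1/4}N.$$
For later use we record that
$$\frac1T\int_T^{2T}\Big(\int|\zeta||v|^2dx+\|P_K(m-v)\|_2^2\Big)dt\lesssim T^{-\theta}M_T. \tag{3.14}$$
As $\|v\|_2^2\le\|P_Kv\|_2^2+K^{-2}D$, we obtain
$$\int\rho|v|^2\le\|P_Km\|_2^2+K^{-2}D+\text{negligible}. \tag{3.15}$$

*Step 2. The potential energy.* Let $\chi$ be smooth, odd and nondecreasing, with $|\chi(z)|\le|z|$. We require $\chi(z)=z$ on $[0,\varepsilon]$ and $\chi$ constant on $[2\varepsilon,\infty)$. Put $b:=\chi(p(\rho))$. If $\varepsilon$ is small in terms of $\delta$, then
$$b^2+|b-\zeta|+|b-p|\lesssim H,\qquad(p-b)b\ge\varepsilon|p-b|,\qquad H\le\big(\tfrac12+\tfrac\delta4\big)b^2+C|p-b|.$$
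For the last inequality, use $H=(\frac12+O(\varepsilon))p^2$ where $|p|\le4\varepsilon$, and $H\lesssim|p|\le2|p-b|$ elsewhere. In particular $\|b\|_q\lesssim E^{1/q}$ for $q\ge2$.

Let $J_K:=K^2(K^2-\Delta)^{-1}$, which has norm $O(K)$ from $L^2$ to $L^\infty$. Define $\mathcal G:=\langle p,(1-J_K)b\rangle$. Then
$$
\begin{aligned}
\mathcal G&=\langle b,(1-J_K)b\rangle+\langle p-b,b\rangle-\langle p-b,J_Kb\rangle\\
&\ge\tfrac12\|(1-P_K)b\|_2^2+\varepsilon\|p-b\|_1-CKE^{3/2}.
\end{aligned}
$$
Since $\|P_K(b-\zeta)\|_2\lesssim KE$, we deduce
$$\int H\le\big(\tfrac12+\tfrac\delta4\big)\|P_K\zeta\|_2^2+C\,\mathcal G+\text{negligible}. \tag{3.16}$$

*Step 3. The multiplier.* Let $\Phi:=\nabla(K^2-\Delta)^{-1}b$, so that $\operatorname{div}\Phi=-(1-J_K)b$ is bounded. For $2\le q<\infty$, Mikhlin's theorem and Young's convolution inequality give
$$\|\nabla^2(K^2-\Delta)^{-1}\|_{L^q\to L^q}\lesssim1,\qquad\|\nabla(K^2-\Delta)^{-1}\|_{L^2\to L^q}\lesssim K^{-2/q}.$$
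By (S1), with the bounded function $\beta:=\rho\,\frac{db}{d\rho}-b$,
$$\partial_t\Phi=-\nabla(K^2-\Delta)^{-1}\big[\operatorname{div}(bv)+\operatorname{div}(bU)+\beta\operatorname{div}v\big].$$
Test the second equation of (3.2) with $\Phi$. The bounds below justify this after mollification in $x$. We get
$$\mathcal G=-\frac d{dt}\langle m,\Phi\rangle+\langle m,\partial_t\Phi\rangle+\langle\mathbb F,\nabla\Phi\rangle-\langle\Pi,\operatorname{div}\Phi\rangle+\langle\mathcal Vv,\Phi\rangle.$$

Since $K^2E\lesssim1$, (3.3) gives, for $f\in L^2$,
$$|\langle m,\nabla(K^2-\Delta)^{-1}f\rangle|\lesssim\big(E^{1/2}K^{-1}+E^{1/q_0}K^{-2/q_0'}\big)\|f\|_2\lesssim K^{-1}E^{1/2}\|f\|_2.$$
We now bound each term.

- The boundary terms are $O(K^{-1}\sup_IE)=O(T^{3/4}M_T)$.
- The term containing $\beta\operatorname{div}v$ is $O(K^{-1}E^{1/2}D^{1/2})$.
- The term containing $bv$ is $O(E^{3/4}\|v\|_4+E^{1/q_0}\|v\|_{q_0'})$. It is negligible by (3.13).
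- The term containing $\rho v\otimes v$ is $O(\|v\|_4^2\|b\|_2+E^{1/\gamma}\|v\|_{3\gamma'}^2\|b\|_{3\gamma'})$. It is negligible by (3.13).
- The terms containing $U$ are $O\big(T^{-1/2}(E^{1/2}\|b\|_2+E^{1/q_0}\|b\|_{q_0'})\big)=O(T^{-1/2}E)$, hence negligible.
- The viscous term is $O(D^{1/2}E^{1/2})$, hence negligible.
- The term containing $\Pi$ is $O(T^{-1/2}E^{1/2})$.

Combining these bounds with (3.15) and (3.16),
$$
\begin{aligned}
\int_IE\le{}&\big(\tfrac12+\tfrac\delta4\big)\int_I\|P_K(\zeta,m)\|_2^2+CT^{1-\theta}M_T\\
&+C\int_I\Big(K^{-2}D+\big(K^{-1}D^{1/2}+T^{-1/2}\big)E^{1/2}\Big).
\end{aligned}
$$
By Young's inequality, the terms containing $E^{1/2}$ contribute at most $\int_I\big(\frac\delta8E+CK^{-2}D+C/T\big)$. Absorbing the first part and dividing by $T$ gives (3.12). ∎

## 4. The low frequencies

### 4.1. A duality identity

All fluxes in (3.2) belong to $L^1_{loc}([1,\infty);L^1+L^2)$. We may therefore test with pairs $(\varphi,\Psi)$ that are $C^1$ in time with values in every $H^r$:
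$$
\begin{aligned}
\frac d{ds}\big(\langle\zeta,\varphi\rangle+\langle m,\Psi\rangle\big)={}&\langle\zeta,\partial_s\varphi+\operatorname{div}\Psi\rangle+\langle m,\partial_s\Psi+\nabla\varphi+\mathcal V\Psi\rangle\\
&-\langle\Pi,\operatorname{div}\Psi\rangle+\langle m,g(\Psi)\rangle+\mathcal N(\Psi).
\end{aligned}\tag{4.1}
$$
Here
$$\mathcal N(\Psi):=\langle\rho v\otimes v-\zeta U\otimes U,\nabla\Psi\rangle+(\gamma-1)\langle H,\operatorname{div}\Psi\rangle-\langle\zeta u,\mathcal V\Psi\rangle.$$
By Lemma 3.3 and (2.1),
$$|\mathcal N(\Psi)|\lesssim s^{-1}[\Psi]_s\big(E+s^{-1/2}E^{1/2}+s^{-1/2}ED^{1/2}\big).$$
Set $h(s):=(1+ED)/s$. Young's inequality, (3.5) and (3.11) give
$$|\mathcal N(\Psi)|\lesssim\frac{[\Psi]_s}s(E+h),\qquad|\langle m,g(\Psi)\rangle|\lesssim\frac{[\Psi]_s}sE^{1/2},\qquad\int_1^\infty s^{3/4}h\,\frac{ds}s<\infty. \tag{4.2}$$
If $\Psi=P_K\Psi$ and $K\sqrt s\le\kappa$, Bernstein's inequality gives
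$$[\Psi]_s\le C_\kappa\,s^{3/4}K\|\Psi\|_4\le C_\kappa'\,(K\sqrt s)^{3/2}\|\Psi\|_2. \tag{4.3}$$

### 4.2. The acoustic part

Let $(\zeta_*,m_*)$ solve the linear system
$$\partial_t\zeta_*+\operatorname{div}m_*=0,\qquad\partial_tm_*+\nabla\zeta_*-\mathcal Vm_*=\nabla\Pi,\qquad(\zeta_*,m_*)(1)=0.$$
This is the sound produced by the centrifugal force of the vortex. The field $m_*$ is a gradient.

**Lemma 4.1.** *For fixed $\kappa>0$ and $K=\kappa/\sqrt T$, as $T\to\infty$,*
$$\|P_K(\zeta_*,m_*)(T)\|_2=\Big(2c_*\big(1-e^{-\nu\kappa^2}\big)\Big)^{1/2}\frac{\log T}{\sqrt T}+O_\kappa(T^{-1/2}).$$

*Proof.* The tail $-\alpha^2/(8\pi^2|x|^2)$ of $\Pi$ does not depend on time. Hence $\partial_t\Pi=t^{-2}\sigma(x/\sqrt t)$ with $\sigma$ a Schwartz function. Integrating by parts in the radius,
$$c_0:=\hat\sigma(0)=-\frac12\int\partial_t|U|^2dx\,\Big|_{t=1}=\|\nabla U_1\|_2^2=\frac{\alpha^2}{8\pi}.$$
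It follows that, for small $k$,
$$\hat\Pi(1,k)=-\int_1^\infty\hat\sigma(\sqrt s\,k)\frac{ds}s=-2c_0\log\frac1{|k|}+O(1).$$

The vector $Y:=(\hat\zeta_*-\hat\Pi,\ i\frac k{|k|}\cdot\hat m_*)$ solves
$$Y'=|k|\begin{pmatrix}0&-1\\1&-\nu|k|\end{pmatrix}Y-\begin{pmatrix}\partial_t\hat\Pi\\0\end{pmatrix},\qquad Y(1)=-\begin{pmatrix}\hat\Pi(1)\\0\end{pmatrix}.$$
For small $k$, the eigenvalues are $\lambda_\pm=-\frac\nu2|k|^2\pm i|k|(1-\nu^2|k|^2/4)^{1/2}$. The unit eigenvectors are orthogonal up to $O(|k|)$. In this basis, the coordinates of $Y(T)$ have moduli $(2^{-1/2}+O(|k|))\,|e^{\lambda_\pm(T-1)}B_\pm|$, where
$$B_\pm:=\hat\Pi(1,k)+\int_1^Te^{-\lambda_\pm(s-1)}\hat\sigma(\sqrt s\,k)\frac{ds}s.$$

Let $1/T\le|k|\le K$. On $[1,1/|k|]$ the integrand is $(c_0+O(|k|s))/s$, which contributes $c_0\log(1/|k|)+O(1)$. On $[1/|k|,T]$, one integration by parts gives $O_\kappa(1)$. So
$$B_\pm=-c_0\log(1/|k|)+O_\kappa(1).$$
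For $|k|<1/T$ we simply have $|B_\pm|\lesssim\log(1/|k|)$. In both cases,
$$|Y(T,k)|=\frac{c_0}2\,e^{-\nu|k|^2T/2}\log T+O_\kappa\Big(1+\big|\log(|k|\sqrt T)\big|\Big).$$
The error term has norm $O_\kappa(T^{-1/2})$ in $L^2(|k|\le K)$, and so does $\hat\Pi(T)$. Finally,
$$\frac{c_0^2}4\cdot\frac1{4\pi^2}\int_{|k|\le K}e^{-\nu|k|^2T}dk=\frac{c_0^2\,(1-e^{-\nu\kappa^2})}{16\pi\nu T}=\frac{2c_*(1-e^{-\nu\kappa^2})}T.\qquad∎$$

The other sources of sound are weakened by dispersion. We measure this with a Strichartz estimate, as Desjardins and Grenier [DG] did for the low Mach number limit.

**Proposition 4.2.** *For fixed $\kappa>0$ and $K=\kappa/\sqrt T$,*
$$
\begin{aligned}
\big\|P_K(\zeta-\zeta_*,\mathbb Qm-m_*)(T)\big\|_2\le{}&\|P_K(\zeta,m)(1)\|_2+C_\kappa T^{-3/4}\\
&+C_\kappa T^{-1/17}\sup_{1\le s\le T}\big(sE(s)/T\big)^{1/2}.
\end{aligned}\tag{4.4}
$$
*In particular, $\|P_K(\zeta,\mathbb Qm)(T)\|_2\to0$ as $T\to\infty$.*

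*Proof.* Take final data $(\varphi_T,\Psi_T)$ of $L^2$ norm one, with Fourier support in $\{|k|\le K\}$ and with $\Psi_T$ a gradient. Solve backward
$$\partial_s\varphi+\operatorname{div}\Psi=0,\qquad\partial_s\Psi+\nabla\varphi=-\nu\Delta\Psi.$$
The $L^2$ norm stays at most one.

The planar Strichartz estimate [GV] states that $\|e^{\pm is\sqrt{-\Delta}}f\|_{L^8_sL^4_x}\lesssim\|f\|_{\dot H^{3/8}}$. Treating $\nu\Delta\Psi$ as a source, we get
$$\|\Psi\|_{L^8(1,T;L^4)}\lesssim K^{3/8}(1+K^2T)\le C_\kappa T^{-3/16}.$$

The pair $(\zeta_*,m_*)$ satisfies (4.1) without its last two terms. By (4.2), it remains to bound
$$\int_1^T[\Psi]_s\,(E^{1/2}+E+h)\frac{ds}s.$$
By (4.3), the contribution of $h$ is $O_\kappa(T^{-3/4})$. By (3.11), $E\lesssim(\log2T)^{1/2}E^{1/2}$. If $\Sigma$ denotes the supremum in (4.4), then (4.3) and Hölder's inequality give
$$\int_1^T[\Psi]_sE^{1/2}\frac{ds}s\le C_\kappa\,\Sigma\,\|s^{-3/4}\|_{L^{8/7}(1,T)}\,\|\Psi\|_{L^8L^4}\le C_\kappa\,\Sigma\,T^{\frac18-\frac3{16}}.$$
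This proves (4.4). The last claim follows from (3.11), Lemma 4.1 and $(\zeta,m)(1)\in L^1+L^2$. ∎

### 4.3. The solenoidal part

We give a crude estimate for large solutions, and a sharp one based on Section 2.

**Proposition 4.3.** *(a) If $K\sqrt T\le2$, then*
$$\|P_K\mathbb Pm(T)\|_2\le\|P_Km(1)\|_2+C(K\sqrt T)^{3/2}\Big(1+\sup_{[1,T]}E\Big). \tag{4.5}$$

*(b) If (1.2) holds with $\mu\in(0,1/2]$, then for fixed $\kappa$ and $K=\kappa/\sqrt T$,*
$$\|P_K\mathbb Pm(T)\|_2\le C_\kappa\Big(T^{-\mu}+T^{-1/8}E(T)^{1/2}+\int_1^T\Big(\frac sT\Big)^{2/3}\big(E+s^{-1/8}E^{1/2}\big)\frac{ds}s\Big). \tag{4.6}$$

*Proof.* Let $\psi_T=P_K\mathbb P\psi_T$ have $L^2$ norm one. For (a), take $\varphi=0$ and $\Psi=e^{(T-s)\Delta}\psi_T$ in (4.1), and use (4.2) and (4.3). We prove (b) in two steps.

*Step 1. The corrector.* Let $\psi$ be given by Corollary 2.3, and write $g=g(\psi)$ and $\mathfrak a:=(s/T)^{2/3}$. Constants may depend on $\kappa$. By (2.1) and (2.10),
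$$\|g\|_q+s\|\partial_sg\|_q\lesssim s^{\frac1q-\frac32}\mathfrak a\qquad\big(q\in\{3/2,\,2,\,\infty\}\big).$$
Taking $\Psi=\psi$ in (4.1) leaves the term $\langle m,\mathbb Qg\rangle$, which is not small. We cancel most of it by choosing
$$\varphi:=(\varepsilon^2-\Delta)^{-1}\operatorname{div}g,\qquad\varepsilon:=s^{-7/8}.$$
Then $\nabla\varphi+\mathbb Qg=J_\varepsilon\mathbb Qg$, and (4.1) becomes
$$\frac d{ds}\big(\langle\zeta,\varphi\rangle+\langle m,\psi\rangle\big)=\langle\zeta,\partial_s\varphi\rangle+\langle m,J_\varepsilon\mathbb Qg\rangle+\mathcal N(\psi). \tag{4.7}$$

The operator $(\varepsilon^2-\Delta)^{-1}\operatorname{div}$ has norm $O(1/\varepsilon)$ on every $L^q$. Also
$$\partial_s\varphi=(\varepsilon^2-\Delta)^{-1}\operatorname{div}\partial_sg+\tfrac7{4s}J_\varepsilon\varphi.$$
Therefore
$$\|\varphi\|_{L^2\cap L^\infty}+s\|\partial_s\varphi\|_{L^2\cap L^\infty}\lesssim s^{-1/8}\mathfrak a.$$
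Moreover,
$$\|J_\varepsilon\mathbb Qg\|_{L^2\cap L^\infty}\lesssim\varepsilon^{1/3}\|g\|_{3/2}+\varepsilon\|g\|_2\lesssim s^{-9/8}\mathfrak a.$$
By (3.5) and (4.2), the right side of (4.7) is $O\big(s^{-1}\mathfrak a\,(E+s^{-1/8}E^{1/2}+h)\big)$. The term $h$ contributes $O(T^{-2/3})$ after integration.

*Step 2. The boundary terms.* At time $T$ we have $\|\varphi\|_\infty\lesssim T^{-5/8}$. So $|\langle\zeta,\varphi\rangle|\lesssim T^{-1/8}E(T)^{1/2}$ by (3.5) and (3.11). At time $1$ we have $|\langle\zeta,\varphi\rangle|\lesssim T^{-2/3}$.

It remains to bound $\langle m(1),\psi(1)\rangle$. Use (2.9) with $r=0$ on $|k|\le T^{-1/2}$, with $r=5/4$ on the dyadic shells up to $|k|=1$, and with $r=2$ beyond. Since $m(1)\in H^{-2}$, condition (1.2) gives
$$|\langle m(1),\psi(1)\rangle|\lesssim T^{-\mu}+\sum_{T^{-1/2}<2^j\le1}2^{2\mu j}\big(2^j\sqrt T\big)^{-5/4}+T^{-2/3}\lesssim T^{-\mu}.\qquad∎$$

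## 5. The nonlinear relaxation

### 5.1. Strategy of the proof

Existence was proved in Proposition 3.4. We first improve (3.11) to a uniform bound. We then rescale the solution, as Carpio [C] did for the vorticity equation. The limit is incompressible, and (GW2) identifies it as the Oseen vortex. This gives part (I). Once the energy is small, the estimate (4.6) supplied by the factorization gives the rates.

### 5.2. A uniform bound on the energy

**Lemma 5.1.** *The function $\bar E$ is bounded.*

*Proof.* Suppose not. Then there are times $T$ for which $\Lambda:=\sup_{[1,T]}\bar E$ is arbitrarily large and $\bar E(T)\ge\Lambda/2$. By (3.11), $\Lambda\lesssim\log T$. Put
$$n:=\lfloor\Lambda^{9/10}\rfloor,\qquad\kappa:=\Lambda^{-2/5},\qquad T_j:=2^{j-n}T\quad(0\le j\le n).$$
For $\Lambda$ large, $T_0\ge\sqrt T$ and $\kappa\ge1/\log T_0$.

By (3.8), $\int_{T_0}^TD\lesssim\Lambda$. So on one of the intervals $I=[T_j,T_{j+1}]$ we have $\int_ID\lesssim\Lambda^{1/10}$. With $K=\kappa/\sqrt{T_j}$, Proposition 4.2 and (4.5) give, on $I$,
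$$\|P_K(\zeta,m)\|_2^2\lesssim1+\kappa^3\Lambda^2\lesssim\Lambda^{4/5}.$$
By (3.12) with $\delta=1$ and (S2), there is $s\in I$ with
$$\bar E(s)\lesssim\Lambda^{4/5}+\kappa^{-2}\Lambda^{1/10}\lesssim\Lambda^{9/10}.$$
Apply (3.8) between $s$ and $T$. This gives $\Lambda\le2\bar E(T)\lesssim\Lambda^{9/10}+n\lesssim\Lambda^{9/10}$, which is false for large $\Lambda$. ∎

### 5.3. Proof of Theorem 1.1, part (I)

**Lemma 5.2.** *Let $V\in L^\infty(0,\infty;L^2_\sigma)\cap L^2_{loc}((0,\infty);H^1)$ solve*
$$\partial_tV-\Delta V+\mathbb P\operatorname{div}F=0,\qquad F:=V\otimes V+V\otimes U+U\otimes V.$$
*If $V(t)\rightharpoonup0$ as $t\to0$, then $V=0$.*

*Proof.* The usual planar regularity estimates on $[t/2,t]$, together with scaling, give $\|\nabla^jV(t)\|_2\lesssim t^{-j/2}$. Hence $\|F\|_{4/3}\lesssim t^{-1/4}$ and $\|\operatorname{div}F\|_{4/3}\lesssim t^{-3/4}$. The initial condition gives
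$$V(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}F(s)\,ds.$$
Splitting the integral at $t/2$, we obtain $\|V\|_{4/3}\lesssim t^{1/4}$ and $\|\nabla V\|_{4/3}\lesssim t^{-1/4}$. Since $\|U\|_4\lesssim t^{-1/4}$, it follows that $\|F\|_1\lesssim1$ and $\|\operatorname{div}F\|_1\lesssim t^{-1/2}$.

Taking the curl removes $\mathbb P$, so
$$\|\operatorname{curl}V(t)\|_1\lesssim\int_0^{t/2}\frac{ds}{t-s}+\int_{t/2}^t\frac{ds}{\sqrt{(t-s)s}}\lesssim1.$$
The same formula shows that $\operatorname{curl}V$ is continuous in $L^1$ for $t>0$. Thus $\operatorname{curl}(U+V)$ satisfies the hypotheses of (GW2), and $V=0$. ∎

**Lemma 5.3.** *For every $L>1$, $\int_T^{LT}\!\int\rho|v|^2|\nabla U|\,dx\,dt\to0$ as $T\to\infty$.*

*Proof.* Set $\rho_\lambda(t,x):=\rho(\lambda^2t,\lambda x)$ and $(v_\lambda,m_\lambda)(t,x):=\lambda\,(v,m)(\lambda^2t,\lambda x)$. Let $\lambda\to\infty$ along a sequence, and let $I\subset(0,\infty)$ be a compact interval.

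*Step 1. Compactness.* By Lemma 5.1, (3.4) and (3.10), $v_\lambda$ is bounded in $L^2(I;H^1)$. Moreover $\|v_\lambda(t)\|_2^2\lesssim1+D(\lambda^2t)$, and the last term tends to zero in $L^1(I)$.

Fix $\kappa>0$. By (3.14) and Proposition 4.2,
$$P_\kappa v_\lambda-P_\kappa\mathbb Pm_\lambda\to0\ \text{ in }L^2(I\times\mathbb R^2),\qquad(\rho_\lambda-1)|v_\lambda|^2\to0\ \text{ in }L^1(I\times\mathbb R^2). \tag{5.1}$$
Now use (4.1)–(4.3) with $\varphi=0$ and a time-independent, divergence-free $\Psi$. Uniformly for $t,t'\in I$,
$$\|P_\kappa\mathbb P(m_\lambda(t)-m_\lambda(t'))\|_2\le C_{\kappa,I}|t-t'|+o(1).$$
By (3.5) and Ascoli's theorem, $P_\kappa\mathbb Pm_\lambda$ is relatively compact in $L^2(I;L^2_{loc})$. The remainder $(1-P_\kappa)v_\lambda$ is $O(1/\kappa)$ in $L^2(I\times\mathbb R^2)$. So a subsequence of $v_\lambda$ converges in $L^2_{loc}((0,\infty)\times\mathbb R^2)$ to some $V\in L^\infty L^2_\sigma\cap L^2_{loc}H^1$.

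*Step 2. The limit vanishes.* We have $\int H(\rho_\lambda)\,dx\lesssim\lambda^{-2}$. With (5.1), this gives
$$m_\lambda\to V,\qquad\rho_\lambda(U+v_\lambda)^{\otimes2}\to(U+V)^{\otimes2}\qquad\text{in }L^1_{loc}.$$
Testing the momentum equation with divergence-free fields shows that $V$ solves the equation of Lemma 5.2. By (4.5) and (5.1), $\|P_\kappa V(t)\|_2\lesssim(\kappa\sqrt t)^{3/2}$ when $\kappa\sqrt t\le2$. Hence $V(t)\rightharpoonup0$ as $t\to0$, and $V=0$.

Therefore $\rho_\lambda|v_\lambda|^2\to0$ in $L^1_{loc}$. With $\lambda=\sqrt T$, the integral in the statement equals $\int_1^L\!\int\rho_\lambda|v_\lambda|^2|\nabla U|$. The energy is bounded and $|\nabla U|\lesssim|x|^{-2}$, so this integral tends to zero. ∎

We now conclude. Fix $\kappa\in(0,1)$ and $n\ge1$, and let $T\to\infty$. By (3.9) and Lemmas 5.1 and 5.3,
$$\int_T^{2^nT}D\le C+o(1),\qquad\bar E(2^nT)\le\inf_{[T,2^nT]}\bar E+o(1),$$
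with $C$ independent of $n$. On one of the $n$ dyadic subintervals, the integral of $D$ is at most $C/n+o(1)$. Apply (3.12) there, and bound the low frequencies by Proposition 4.2 and (4.5). We obtain
$$\limsup_{t\to\infty}\bar E(t)\lesssim\kappa^3+\frac1{\kappa^2n}.$$
Letting $n\to\infty$ and then $\kappa\to0$ proves part (I). ∎

### 5.4. Proof of Theorem 1.1, parts (II) and (III)

*Step 1. The upper bound.* Let $e(t):=t^{-\mu}$ if $\mu<1/2$, and $e(t):=t^{-1/2}(1+\alpha^2\log t)$ if $\mu=1/2$. Then $e(s)\le(t/s)^{1/2}e(t)$ for $s\le t$. Define
$$A(t):=\sup_{1\le s\le t}M_s^{1/2}/e(s).$$

By (3.10), $M_{2T}\lesssim M_s$ for all $s\in[T,2T]$. Average this in $s$, and use (3.12) with $\delta=1$ and (3.10). Fixing $\kappa$ large, we find for large $T$
$$M_{2T}\le\frac18M_T+C\sup_{t\in[T,2T]}\big\|P_{2\kappa/\sqrt t}\,(\zeta,m)(t)\big\|_2^2+\frac CT. \tag{5.2}$$

The integral in (4.6), at time $t$, is at most
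$$A(t)\,e(t)\int_1^t\Big(\frac st\Big)^{1/6}\big(E^{1/2}+s^{-1/8}\big)\frac{ds}s.$$
By part (I), the last integral tends to zero. Lemma 4.1, (4.4) and (4.6) therefore give
$$\big\|P_{2\kappa/\sqrt t}\,(\zeta,m)(t)\big\|_2\le e(t)\big(C+o(1)A(t)\big).$$
Inserting this in (5.2) yields $M_{2T}/e(2T)^2\le\frac12A(2T)^2+C$ for all large $T$. Hence $A$ is bounded, that is,
$$\bar E(t)\le Ce(t)^2. \tag{5.3}$$
This proves part (II), and part (III) when $\alpha=0$.

*Step 2. The low frequencies.* Let $\mu=1/2$ and $\ell(t):=(\log t)^2/t$. Fix $\kappa$ and put $K=\kappa/\sqrt t$. By (5.3), the right sides of (4.4) and (4.6) are $O_\kappa(t^{-1/2})$. Lemma 4.1 then gives
$$\tfrac12\|P_K(\zeta,m)(t)\|_2^2=\big(c_*(1-e^{-\nu\kappa^2})+o(1)\big)\,\ell(t). \tag{5.4}$$

*Step 3. The lower limit.* Let $\delta>0$ be small. The part of $(\zeta,w)$ supported in $\{|\zeta|\le\delta\}$ has squared $L^2$ norm at most $2(1+C\delta)E$. The remaining part has $L^1$ norm $O_\delta(E)$. Since $m=w+\zeta U$, we get
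$$\tfrac12\|P_K(\zeta,m)\|_2^2\le(1+C\delta+o(1))\,E.$$
Combine this with (5.4), and let $\delta\to0$ and $\kappa\to\infty$. This gives $\liminf E/\ell\ge c_*$.

*Step 4. The upper limit.* Apply (3.12) on $I=[T,(1+\delta)T]$. By (3.10), (5.3) and (5.4),
$$\frac1{|I|}\int_IE\le\big((1+\delta)c_*+C_\delta'\kappa^{-2}+o(1)\big)\,\ell(T).$$
For $s\in I$, (3.9) and (5.3) give
$$\bar E\big((1+\delta)T\big)\le\bar E(s)+\big(C\delta+o(1)\big)\,\ell(T).$$
Average over $s\in I$ and use (S2). Let $T\to\infty$, then $\kappa\to\infty$, then $\delta\to0$. We obtain $\limsup E/\ell\le c_*$, which completes the proof of Theorem 1.1. ∎

### 5.5. Open questions

It would be useful to replace the compactness in Lemma 5.3 by an estimate, and so bound the relaxation time in terms of $\alpha$ and the data.

A second question concerns heat-conducting gases. A vortex dissipates energy at the rate $\alpha^2/(8\pi t)$, so the total heat it releases grows like $\log t$. The resulting thermal expansion should contribute at the same order as the sound computed here, and so change the constant $c_*$.

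## References

[BFH] D. Breit, E. Feireisl, M. Hofmanová, *Solution semiflow to the isentropic Euler system*, Arch. Ration. Mech. Anal. 235 (2020).

[C] A. Carpio, *Asymptotic behavior for the vorticity equations in dimensions two and three*, Comm. Partial Differential Equations 19 (1994).

[DG] B. Desjardins, E. Grenier, *Low Mach number limit of viscous compressible flows in the whole space*, Proc. R. Soc. Lond. A 455 (1999).

[DX] R. Danchin, J. Xu, *Optimal time-decay estimates for the compressible Navier–Stokes equations in the critical $L^p$ framework*, Arch. Ration. Mech. Anal. 224 (2017).

[F] E. Feireisl, *Dynamics of Viscous Compressible Fluids*, Oxford Univ. Press, 2004.

[FH] G. Ferriere, M. Hillairet, *Unbounded-energy solutions to the fluid+disk system and long-time behavior for large initial data*, arXiv:2201.01949.

[FJN] E. Feireisl, B. J. Jin, A. Novotný, *Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier–Stokes system*, J. Math. Fluid Mech. 14 (2012).

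[FNP] E. Feireisl, A. Novotný, H. Petzeltová, *On the existence of globally defined weak solutions to the Navier–Stokes equations*, J. Math. Fluid Mech. 3 (2001).

[FP] E. Feireisl, H. Petzeltová, *Large-time behaviour of solutions to the Navier–Stokes equations of compressible flow*, Arch. Ration. Mech. Anal. 150 (1999).

[GM1] Th. Gallay, Y. Maekawa, *Long-time asymptotics for two-dimensional exterior flows with small circulation at infinity*, Anal. PDE 6 (2013).

[GM2] Th. Gallay, Y. Maekawa, *Existence and stability of viscous vortices*, in Handbook of Mathematical Analysis in Mechanics of Viscous Fluids, Springer; arXiv:1610.08384.

[GMM] M. P. Gualdani, S. Mischler, C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr. 153 (2017); arXiv:1006.5523.

[GV] J. Ginibre, G. Velo, *Generalized Strichartz inequalities for the wave equation*, J. Funct. Anal. 133 (1995).

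[GW] Th. Gallay, C. E. Wayne, *Global stability of vortex solutions of the two-dimensional Navier–Stokes equation*, Comm. Math. Phys. 255 (2005).

[HHW] L. He, J. Huang, C. Wang, *Global stability of large solutions to the 3D compressible Navier–Stokes equations*, Arch. Ration. Mech. Anal. 234 (2019).

[HW] X. Hu, G. Wu, *Optimal decay rates of isentropic compressible Navier–Stokes equations with discontinuous initial data*, J. Differential Equations 269 (2020).

[HZ] D. Hoff, K. Zumbrun, *Multi-dimensional diffusion waves for the Navier–Stokes equations of compressible flow*, Indiana Univ. Math. J. 44 (1995).

[L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford Univ. Press, 1998.

[MN] A. Matsumura, T. Nishida, *The initial value problem for the equations of motion of compressible viscous and heat-conductive fluids*, Proc. Japan Acad. Ser. A 55 (1979).

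[Mo] C. Mouhot, *Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials*, Comm. Math. Phys. 261 (2006).

[NS] A. Novotný, I. Straškraba, *Introduction to the Mathematical Theory of Compressible Flow*, Oxford Univ. Press, 2004.

[R1] L. M. Rodrigues, *Asymptotic stability of Oseen vortices for a density-dependent incompressible viscous fluid*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[R2] L. M. Rodrigues, *Vortex-like finite-energy asymptotic profiles for isentropic compressible flows*, Indiana Univ. Math. J. 58 (2009).

[S] M. E. Schonbek, *$L^2$ decay for weak solutions of the Navier–Stokes equations*, Arch. Ration. Mech. Anal. 88 (1985).

[W] M. Wiegner, *Decay results for weak solutions of the Navier–Stokes equations on $\mathbb R^n$*, J. London Math. Soc. 35 (1987).
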